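# Rigidity without unipotent elements: division rings and bounded groups over henselian fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the abstract homomorphisms with Zariski dense image from the multiplicative group of an arbitrary division ring to a simple algebraic group. It follows that a noncommutative central division algebra, over any field, is determined by its multiplicative group up to isomorphism or anti-isomorphism, and is bi-interpretable with that group modulo its centre. We also prove that, outside a few small characteristics, a bounded open subgroup of a simple algebraic group over a henselian field interprets the field, and that isomorphisms between such subgroups are standard.

## 1. Introduction

Does the abstract group $G(k)$, or a large subgroup of it, remember the field $k$ and the simple algebraic group $G$?

**Known results.** For isotropic $G$ over an infinite field, Borel and Tits [BT] showed that homomorphisms with Zariski dense image in a simple group come from field embeddings and isogenies. The field is recovered from root subgroups. Definability results of the same kind appear in [KRT, ST].

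Anisotropic groups have no root subgroups, and the known results need special fields or special groups.

- Weisfeiler treated real closed fields, and groups split by quadratic extensions [W1, W2]; see also the survey [W3].
- Margulis treated global fields [M].
- Pink treated compact open subgroups over local fields [Pi].
- Bi-interpretability with the field is known for centreless simple compact Lie groups [NP] and for simple groups over real closed fields [PPS].
- Bays and Peterzil [BP], addressing questions of Cherlin and Nesin, proved that the infinitesimal subgroup of a simple compact Lie group is bi-interpretable with a real closed valued field. They deduced an isomorphism theorem. Their proof uses a subgroup of type $\mathrm{SO}_3$ and the o-minimal trichotomy theorem.

The basic anisotropic group over a general field is $\mathrm{PGL}_1(D)$, for a central division algebra $D$. Isomorphisms of $\mathrm{GL}_m(D)$ for $m\ge2$ are classical [D]. For $m=1$ and degree at least $3$, I know of no isomorphism theorem over general fields. Our first result treats all homomorphisms with dense image, for all division rings.

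An *invariant valuation ring* of a division ring $D$ is a conjugation-invariant subring $V$ that contains $x$ or $x^{-1}$ for each $x\ne0$. Write $\mathfrak m$ for its maximal ideal.

**Theorem A.** *Let $D$ be any division ring, $H$ an adjoint simple algebraic group over an algebraically closed field $K$, and $\rho:D^\times\to H(K)$ a homomorphism with Zariski dense image. There is an invariant valuation ring $V\subseteq D$ for which one of the following holds.*

1. *$\rho$ factors through the value group $D^\times/V^\times$.*
2. *$V/\mathfrak m$ has finite degree $n\ge2$ over its centre. There are a ring homomorphism $\varphi:V\to M_n(K)$ with kernel $\mathfrak m$ and an isomorphism of algebraic groups $\theta:\mathrm{PGL}_n\to H$ such that $\rho(v)=\theta([\varphi(v)])$ for all $v\in V^\times$.*

*If $D$ is finite-dimensional over its centre, then (2) holds. If $\ker\rho$ is central, then (2) holds with $V=D$.*

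In case (2) the formula determines $\rho$, because $V^\times$ is normal and has dense image. Case (1) occurs for Mal'cev–Neumann series over an ordered free group.

**Corollary B.** *Let $E$ be a noncommutative division algebra, finite-dimensional over its centre $\ell$. Let $D$ be any division ring, with centre $k$.*

1. *Every isomorphism $D^\times/k^\times\to E^\times/\ell^\times$ is induced by a ring isomorphism, or by $x\mapsto f(x)^{-1}$ for a ring anti-isomorphism $f$. Hence $D^\times\cong E^\times$ if and only if $D\cong E$ or $D\cong E^{\mathrm{op}}$.*
2. *$D^\times\equiv E^\times$ if and only if $D\equiv E$ or $D\equiv E^{\mathrm{op}}$.*
3. *The pure group $E^\times/\ell^\times$ is bi-interpretable with $E$, and hence with $\ell$.*

Throughout, definability allows parameters.

Our second theorem covers groups of every type. Call a nondiscrete Hausdorff topological field $k$ *topologically henselian* if étale morphisms of $k$-varieties induce open maps on $k$-points. Examples are henselian nontrivially valued fields of any rank, real closed fields, and fraction fields of henselian local domains such as $\mathbb C[[x,y]]$; see [DWY], where the term is "gt-henselian". A set $S\subseteq k$ is *bounded* if every neighbourhood of $0$ contains $US$ for some neighbourhood $U$ of $0$.

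Let $G$ be an adjoint absolutely simple $k$-group with simply connected cover $\tilde G$. Call $\Gamma\le G(k)$ *bounded* if every regular function is bounded on it, and *open* if its preimage in $\tilde G(k)$ is open. In the next two statements we exclude types $A_1,B_n,C_n,F_4$ in characteristic $2$ and type $G_2$ in characteristic $3$.

**Theorem C.** *Let $k$ be topologically henselian and let $\Gamma\le G(k)$ be bounded and open.*

1. *The pure group $\Gamma$ is bi-interpretable with the field $k$ expanded by a predicate for $\Gamma$.*
2. *If $\Gamma'\le G'(k')$ is another such group, every abstract isomorphism $\Gamma\to\Gamma'$ is induced by an isomorphism of topological fields $\phi:k\to k'$ followed by a $k'$-isomorphism ${}^\phi G\to G'$.*

**Corollary D.** *Let $k,k'$ be henselian nontrivially valued fields or real closed fields, and let $G,G'$ be anisotropic. Then $G(k)$ is bi-interpretable with $k$, and every isomorphism $G(k)\to G'(k')$ has the form in Theorem C.*

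The bi-interpretation and isomorphism theorems of [BP] for simple compact groups are the case of Theorem C in which $k$ is real closed and $\Gamma$ is the infinitesimal subgroup. Theorem C needs neither subgroups of rank one nor any tameness of the theory of $k$.

We do not settle the anisotropic problem over arbitrary fields for $\mathrm{SL}_1(D)$ or for the other types.

**Antecedents.** Valuations were extracted from commutation in quotients of $D^\times$ by Rapinchuk and Segev [RS]. Viewing a multiplicative group as a projective space goes back to Bogomolov and Tschinkel's reconstruction of function fields. Section 4 uses the group chunk method of Weil and Hrushovski. Lemma 6.1 is van der Waerden's commutator argument, which is also used for definability in [AM].

## 2. Centralizers and sums

In Sections 2–4, $D,H,K,\rho$ are as in Theorem A, and $k$ is the centre of $D$. Write $\bar x=\rho(x)$, and let $C(h)$ be the centralizer of $h$ in $H$. By density, $\rho(k^\times)=1$. We use the following standard results.

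- **(F1)** The group of points of $H$ over an algebraically closed field is simple. The centralizer of a generic element is a maximal torus. Only finitely many subgroups occur as $C(s)$ for $s$ in a given maximal torus [S].
- **(F2)** Every nontrivial word map $H^m\to H$ is dominant [B].
- **(F3)** A group definable in $K$ is definably isomorphic to an algebraic group [Po, Theorem 4.13]. Definable subgroups of algebraic groups are closed.
- **(F4)** An abstract isomorphism $\mathrm{PGL}_n(K)\to H(K)$ is a field automorphism followed by an isomorphism of algebraic groups [BT].

Call $g,g'\in H$ *apart* if no nontrivial element of $C(g)$ commutes with a nontrivial element of $C(g')$. This is a constructible condition.

**Lemma 2.1.** *Let $K_1\supseteq K$ be algebraically closed.*

*(a) If $g$ is generic over $K_1$ and $1\ne h\in H(K_1)$, then $C(g)\cap C(h)=1$.*

*(b) Independent generic elements of $H$ are apart.*

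*Proof.* (a) Fix a maximal torus $T$ over $K$. We may write $g=y^{-1}ty$ with $(y,t)$ generic in $H\times T$ over $K_1$. Suppose that $y^{-1}sy$ commutes with $h$, where $1\neq s\in T$. Then $yhy^{-1}\in C(s)$. By (F1), $C(s)$ is a proper closed subgroup defined over $K$. As $y$ is generic, $C(s)$ contains the whole conjugacy class of $h$. This contradicts simplicity.

(b) Let $g,g'$ be independent generics, and let $K_1$ be the algebraic closure of $K(g)$. For $1\ne s\in C(g)$, (F1) gives $C(s)=C(h)$ for some $1\ne h\in H(K_1)$. Apply (a) to $g'$. ∎

Call $X,Y,Z\in H$ *aligned* if $XZ^{-1}$ and $YZ^{-1}$ commute, that is, if the three points lie in a coset of an abelian subgroup. Alignment is symmetric and is invariant under left and right translation. The points aligned with $X,Y$ form the coset
$$L(X,Y)=C(XY^{-1})\,Y.$$
Since $ab^{-1}\pm1$ commutes with $ab^{-1}$, we have
$$\rho(a\pm b)\in L(\bar a,\bar b)\qquad\text{whenever } a,\ b,\ a\pm b\ne0. \tag{1}$$

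**Lemma 2.2.** *Let $a,z,w\in D^\times$, and suppose that $\bar w\bar z^{-1}$ and $\bar w\bar a^{-1}$ are apart. If $\rho(z-a)=\bar z$, then $\rho(w-a)=\bar w$ or $\rho(w-z)=\bar z$.*

*Proof.* Apartness gives $w\ne z,a$. By (1),
$$s=\rho(w-z)\bar z^{-1}\in C(\bar w\bar z^{-1}),\qquad t=\rho(w-a)\bar w^{-1}\in C(\bar w\bar a^{-1}).$$
Applying (1) to $w-a=(w-z)+(z-a)$ gives $\rho(w-a)\in C(s)\bar z$. This coset also contains $\bar w$, so $t\in C(s)$. Hence $s=1$ or $t=1$. ∎

## 3. The valuation

Take a sufficiently saturated elementary extension $(D^*,K^*,\rho)$ of $(D,K,\rho)$, in a language naming all relations. Lemma 2.2 holds there too. Call $z\in (D^*)^\times$ *generic* if $\bar z$ is generic in $H$ over $K$. For generic $z$ put
$$A_z=\{a\in D:\rho(z-a)=\bar z\}.$$
Call $\rho$ *nondegenerate* if every $A_z$ is $\{0\}$.

For $x,y\in D$, write $x\preceq y$ if every $A_z$ that contains $y$ also contains $x$. Put $V=\{x:x\preceq1\}$.

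**Proposition 3.1.** *$V$ is an invariant valuation ring, and $\rho(1+\mathfrak m)=1$.*

*Proof.* We first show that the sets $A_z$ form a chain. Suppose $a\in A_z\setminus A_w$ and $b\in A_w\setminus A_z$. The set $A_w$ depends only on the type of $w$ over the original structure. Replacing $w$ by a realization of a coheir of that type over $z$, we may assume that $\bar z,\bar w$ are independent over $K$. Lemmas 2.1(b) and 2.2, applied with $a$, give $\rho(w-z)=\bar z$. Applied with $b$, they give $\rho(z-w)=\bar w$. This is a contradiction.

Thus $\preceq$ is a total preorder. It is invariant under left and right multiplication, since $bA_zc=A_{bzc}$ for $b,c\in D^\times$. In particular $-1\preceq1\preceq-1$.

Suppose $y\preceq x$ and $x\in A_z$. Then $z-x$ is generic and $-x\in A_{z-x}$. Hence $y\in A_{z-x}$, so $\rho(z-x-y)=\bar z$. This shows $x+y\preceq x$. It follows that $V$ is an invariant valuation ring.

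Let $0\ne m\in\mathfrak m$. There is a generic $z$ with $m\in A_z$ and $1\notin A_z$. Then $t=\rho(z-1)\bar z^{-1}$ is a nontrivial element of $C(\bar z)$. Applying (1) to $1-m=(z-m)-(z-1)$ gives $\rho(1-m)\in C(t)\bar z=C(t)$. By Lemma 2.1(a), $\rho(1-m)=1$. ∎

**Proposition 3.2.** *If $\rho(V^\times)\ne1$, then the induced homomorphism $(V/\mathfrak m)^\times\to H(K)$ has dense image and is nondegenerate.*

*Proof.* The closure of $\rho(V^\times)$ is a nontrivial normal subgroup, so it is $H$. Put
$$P=\{x\in D\setminus\{0,1\}:\rho(1-x)=1\}.$$
This set is conjugation-invariant. For generic $w$, we have $1\in A_w$ if and only if $w^{-1}\in P^*$. We need two further properties.

(i) If $x,x^{-1}\in P$, then $\bar x=1$. This follows from $1-x^{-1}=-x^{-1}(1-x)$.

(ii) If $x,y\in P$ and $C(\bar x)\cap C(\bar y)=1$, then $xy\in P$. Indeed, $xy\ne1$, and $1-xy=(1-x)+x(1-y)$. By (1), $\rho(1-xy)$ commutes with $\bar x$. It also commutes with $\bar x\bar y$, so it is trivial.

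Suppose that nondegeneracy fails. After scaling, some generic unit of $V^*$ lies in $P^*$, so $\rho(P\cap V^\times)$ is dense. By Lemma 2.1(b), we can choose $m\in P\cap V^\times$ such that $\bar w$ and $\bar w\bar m^{-1}$ are apart for every generic $w$.

Lemma 2.2, with $(a,z)=(m,1)$, shows that $m\in A_w$ or $w\in P^*$. In the first case $1\in A_w$, because $m$ is a unit. So $w\in P^*$ or $w^{-1}\in P^*$ for every generic $w$. By saturation there is a dense open $O\subseteq H$ such that
$$\bar x\in O\ \Longrightarrow\ x\in P\ \text{ or }\ x^{-1}\in P. \tag{2}$$

Let $N=\dim H$. Consider the following words in variables $g_1,h_1,\dots,g_N,h_N$:
$$y_i=h_ig_ih_i^{-1},\quad c_i=y_i^{-1}g_i,\quad z_i=y_1\cdots y_i,\quad d_i=z_i^{-1}g_1\cdots g_i.$$
We have $d_1=c_1$, and for $i\geq2$,
$$z_i=z_{i-1}\cdot y_i,\qquad d_i=(y_i^{-1}d_{i-1}y_i)\cdot c_i. \tag{3}$$
At a generic point of $H^{2N}$, the two factors in each product in (3) are independent generics, by (F2). So there is a dense open $W\subseteq H^{2N}$ on which these pairs of factors have trivial common centralizer, and on which all $g_i,c_i$ lie in $O$. Shrink $W$ so that it is invariant under inverting any coordinate.

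Choose $g_i\in V^\times$ such that $W$ has a point with $g$-coordinates $\bar g_1,\dots,\bar g_N$. By (2), after inverting some of them, all $g_i$ lie in $P$. Choose $h_i\in D^*$ with independent generic images. Inverting $h_i$ replaces $c_i$ by a conjugate of $c_i^{-1}$, so by (2) we may assume that all $c_i$ lie in $P^*$. By (ii) and (3), both $z_N$ and $d_N$ lie in $P^*$.

The element $z=z_N$ is generic, because a product of $\dim H$ nontrivial conjugacy classes is dense. To see this, note that multiplying by a nontrivial class $\mathcal C$ increases the dimension of any proper irreducible closed set. Otherwise that set would be invariant under right multiplication by $\mathcal C\mathcal C^{-1}$, which generates $H$.

Now $d_N\in P^*$ says that the unit $g_1\cdots g_N$ belongs to $A_z$. Hence $1\in A_z$, so $z^{-1}\in P^*$. Since also $z\in P^*$, this contradicts (i). ∎

## 4. The nondegenerate case

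**Proposition 4.1.** *Suppose that $\rho$ is nondegenerate. Then $\rho=\theta\circ[\varphi]$, where $n\ge2$, $\theta:\mathrm{PGL}_n\to H$ is an isomorphism, and $\varphi:D\to M_n(K)$ is a ring embedding that maps $k$ into $K$ and induces $D\otimes_kK\cong M_n(K)$.*

We will make the additive group of $D$ act birationally on a subvariety of $H^3$. This action replaces the missing root subgroup.

**Step 1: frames.** A *frame* is a family $F=(F_a)_{a\in D}$ of points of $H$ over an extension of $K$ such that:

- each $F_a$ is generic over $K$;
- for $a\ne b$, we have $F_a\ne F_b$, and $F_a,F_b,\rho(a-b)$ are aligned.

We claim that frames exist. It suffices to find $x\in D^*$ such that $x-a$ is generic for all $a\in D$. Then $F_a=\rho(x-a)$ is a frame, by (1) and nondegeneracy. By saturation, it is enough to arrange $\rho(x-a)\notin Z$ for all $a$ in a finite set $I\subseteq D$, where $Z\subsetneq H$ is closed.

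Let $d=\dim H$ and $N>d|I|$. By density, choose $u_1,\dots,u_N\in D^\times$ successively, so that $\bar u_i^{-1}Z$ contains no irreducible component of any intersection of the earlier translates. Then each point of $H$ lies in at most $d$ of these translates.

The abelian group $(D,+)$ has an invariant finitely additive probability measure $\mu$ defined on all subsets. Points have measure zero, since $D$ is infinite. For some $i$, the set
$$S=\{0\}\cup\{y\ne0:\rho(u_iy)\in Z\}$$
has measure at most $d/N$. So there is $y$ with $y-u_i^{-1}a\notin S$ for all $a\in I$. Take $x=u_iy$.

**Step 2: three coordinates determine a frame.** Let $F$ be a frame. We first show that for distinct $a,b\in D^\times$,
$$\bar a=\bar b\ \Longrightarrow\ \rho(a-b)=\bar a. \tag{4}$$
Both $F_a$ and $F_b$ lie in $T\bar a$, where $T$ is the torus $C(F_0\bar a^{-1})$. Thus $t=F_aF_b^{-1}$ is a nontrivial element of $T$, and $\rho(a-b)\in C(t)F_b=C(t)\bar a$. Lemma 2.1(a) gives (4).

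Fix $j\in D^\times$ with $\bar j\ne1$, and put $B=\{0,1,j\}$. Let $a\notin B$. The three elements $h_b=\rho(a-b)$, $b\in B$, are not all equal, since otherwise (4) would give $\rho(1)=\rho(a)=\rho(j)$. Choose $b,c\in B$ with $h_b\ne h_c$.

The elements $F_ah_b^{-1}$ and $F_bh_b^{-1}$ are generic and commute, so they have the same centralizer $T_b$. Thus $L(F_b,h_b)=T_bF_a$, and likewise for $c$. An element of $T_b\cap T_c$ commutes with $F_ah_b^{-1}$ and with $h_bh_c^{-1}$, so it is trivial by Lemma 2.1(a). Therefore
$$\{F_a\}=L(F_b,h_b)\cap L(F_c,h_c). \tag{5}$$
So $F_a$ is a $K$-definable function of $F|_B$. This function does not depend on the frame, and as $a$ varies these functions lie in a single definable family.

**Step 3: an algebraic group.** From now on, types and definability refer to algebraically closed fields. The types of frames over $K$ form a nonempty compact space $\mathcal X$. By (5), restriction to $B$ embeds $\mathcal X$ as a closed subset of the type space of $H^3$, and preserves transcendence degree. Only finitely many of these types have the maximal transcendence degree, since infinitely many would accumulate at a type of larger transcendence degree.

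The affine group $D\rtimes D^\times$ acts on frames. For $\gamma(a)=ua+c$, put
$$(\gamma F)_a=\bar u\,F_{\gamma^{-1}(a)}.$$
This action preserves transcendence degree over $K$. Hence some $q\in\mathcal X$ is fixed by a normal subgroup $\Lambda$ of finite index. The translations in $\Lambda$ form a nonzero left ideal of $D$. So $\Lambda=D\rtimes\Gamma_0$, with $\Gamma_0$ normal of finite index in $D^\times$.

Let $p$ be the restriction of $q$ to $B$. Let $\mathcal G$ be the group of germs at $p$ of $K$-definable partial injections that preserve $p$. By definability of $p$ and elimination of imaginaries, $\mathcal G$ is a directed union of definable sets, on each of which multiplication and inversion are definable. By Step 2, the rule $F|_B\mapsto(\gamma F)|_B$ defines a homomorphism $\Lambda\to\mathcal G$ whose image lies in one definable subset.

Choose a definable $Z\subseteq\mathcal G$ containing this image, of least Morley rank and then least degree. The set
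$$S=\{g\in\mathcal G:\dim(gZ\,\triangle\,Z)<\dim Z\}$$
is a subgroup. It is definable, because it lies in $ZZ^{-1}$ and dimension is definable. It contains the image of $\Lambda$: for $g$ in that image, $Z\cap gZ$ still contains the image, and minimality applies. By (F3) we may regard $S$ as an algebraic group.

Let $A$ and $M$ be the closures in $S$ of the images of the translation group $D$ and of $\Gamma_0$. Then $A$ is commutative and is normalized by $M$. The map $D\to A$ is injective, because the $F_a$ are distinct. In particular $\dim A>0$.

The germs in $S$ that transform the coordinate $F_0$ into $hF_0$, for some $h\in H(K)$, form a definable subgroup. It contains the image of $\Gamma_0$, hence $M$. We obtain a definable homomorphism
$$\eta:M\to H(K)$$
that induces $\rho$ on $\Gamma_0$. By density it is surjective.

Let $M_0$ be the centralizer of $A$ in $M$. We claim that $\eta(M_0)=1$. An element $m\in M_0$ commutes with translation by $1$, so it sends $(F_0,F_1)$ to $(\eta(m)F_0,\eta(m)F_1)$. Since $m$ preserves $p$, this new pair is aligned with $1$. Hence $\eta(m)^{-1}\in L(F_0,F_1)$. As $F_0\ne F_1$, this is a proper subvariety, and it cannot contain $H(K)$. So the normal subgroup $\eta(M_0)$ is trivial.

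**Step 4: a ring homomorphism.** The additive span $R$ of $\Gamma_0$ is $D$. Indeed, $R$ is an infinite division subring, since every nonzero element has a power in $\Gamma_0$. If $a\notin R$, there are $r\ne r'$ in $R$ and $u\in\Gamma_0$ with $a+r=u(a+r')$. Then $u\ne1$ and $(1-u)a\in R$, a contradiction.

The preimage in $D$ of the identity component of $A$ is therefore a nonzero left ideal. So $A$ is connected.

Each $u\in\Gamma_0$ acts on $A$ by an algebraic automorphism that extends left multiplication on $D$. If $\sum n_iu_i=0$ in $D$, with $n_i\in\mathbb Z$, then the corresponding endomorphism of $A$ vanishes on a dense subgroup, so it is zero. Taking differentials gives a unital ring homomorphism
$$D\to\operatorname{End}_K(\operatorname{Lie}A)$$
that agrees on $\Gamma_0$ with the adjoint action of $M$.

Let $W_1,\dots,W_s$ be the composition factors of $\operatorname{Lie}A$ under $M$, or equivalently under $D$. Let $M_i$ be the kernel of $M\to\mathrm{PGL}(W_i)$, and put $M'=M_1\cap\dots\cap M_s$.

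The group $M'/M_0$ is solvable. To see this, let $(\mathcal O,\mathfrak n)$ be the local ring of $A$ at the identity. The derived subgroup of $M'$ acts unipotently on $\operatorname{Lie}A$, hence on every $\mathcal O/\mathfrak n^e$. The kernels of the actions of $M$ on these spaces form a descending chain of closed subgroups with intersection $M_0$. So one of them equals $M_0$, and Kolchin's theorem applies.

It follows that $\eta(M')=1$. If $\eta(M_i)=H(K)$ for all $1\le i\le s$, then the iterated commutator of these subgroups, which lies in $M'$, would map onto $H(K)$. Hence $\eta(M_i)=1$ for some $i\ge1$.

Let $\varphi:D\to\operatorname{End}(W_i)=M_n(K)$ be the corresponding homomorphism. By the theorems of Schur and Burnside, $\varphi(k)\subseteq K$, and the simple algebra $D\otimes_kK$ maps onto $M_n(K)$. So this map is an isomorphism. In particular $k$ is infinite and $\varphi(D)$ is Zariski dense in $M_n(K)$. Thus $M\to\mathrm{PGL}_n(K)$ is onto.

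Consequently $\eta$ induces a surjection $\theta:\mathrm{PGL}_n(K)\to H(K)$. So $n\ge2$, and $\theta$ is an isomorphism by simplicity. By (F4), after composing $\varphi$ with an automorphism of $K$, we may take $\theta$ to be algebraic.

Finally, $\rho$ and $\rho'=\theta\circ[\varphi]$ agree on the normal subgroup $\Gamma_0$. For any $x\in D^\times$, the element $\rho(x)^{-1}\rho'(x)$ therefore centralizes the dense subgroup $\rho(\Gamma_0)$. So $\rho=\rho'$. ∎

## 5. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Take $V$ from Proposition 3.1. If $\rho(V^\times)=1$, we are in case (1). Otherwise, Propositions 3.2 and 4.1, the latter applied to $V/\mathfrak m$, give case (2).

Suppose that $D$ is finite-dimensional over $k$. In a polynomial relation over $k$ for $x\in D^\times$, two nonzero terms have the same value. So a positive power of the value of $x$ is central in the value group. Roots are unique in a totally ordered group, so the value group is abelian. This excludes case (1).

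Suppose that $\ker\rho$ is central. Then $\mathfrak m$ is central. If $0\ne m\in\mathfrak m$, then $Vm\subseteq\mathfrak m$ makes $V$ central and $D$ commutative, which is impossible. Thus $V=D$, and case (2) holds. ∎

*Proof of Corollary B.* (1) Let $K$ be an algebraic closure of $\ell$. The field $\ell$ is infinite by Wedderburn's theorem, so $E^\times/\ell^\times$ is dense in $\mathrm{PGL}_n(K)$, where $n=\deg E$. Apply Theorem A. Every automorphism of $\mathrm{PGL}_n$ is inner, or inner composed with inverse transpose. So the given isomorphism is $[x]\mapsto[f(x)]$ or $[x]\mapsto[f(x)^{-1}]$, where $f:D\to E\otimes_\ell K$ is respectively a homomorphism or an anti-homomorphism. Moreover $f$ maps $k$ into $K$, and $k$-bases to $K$-bases. It remains to show that $f(D)=E$.

For noncentral $x$, write $f(x)=\lambda e$ with $\lambda\in K^\times$ and $e\in E\setminus\ell$. The element $f(1+x)=1+\lambda e$ is also a scalar multiple of an element of $E$. Comparing coordinates in an $\ell$-basis beginning with $1,e$ gives $\lambda\in\ell$. Central elements are differences of noncentral ones, so $f(D)\subseteq E$.

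For $\lambda\in\ell$ and noncentral $x$, surjectivity of the given isomorphism makes $\lambda+f(x)$ a scalar multiple of some $f(y)$. Comparing coordinates in the image of a $k$-basis beginning with $1,x$ gives $\lambda\in f(k)$. So $f(k)=\ell$, and $f(D)=E$ by dimension.

(2) Apply (1) to the isomorphic ultrapowers supplied by the Keisler–Shelah theorem. The converse is clear.

(3) Put $\Gamma=E^\times/\ell^\times$. Let $X\subseteq\Gamma^m$ be definable in the ring $E$ over a finite set $I$. We may assume that $I$ consists of noncentral elements and that, if $n\ge3$, it contains an element of degree at least $3$ over $\ell$. Put $I'=\{[c],[1+c]:c\in I\}$.

Take a special elementary extension $E^*$, with corresponding group $\Gamma^*$. An automorphism of $\Gamma^*$ fixing $I'$ comes from a map $f$ as in (1). If $n=2$, we may take $f$ to be a ring automorphism, by composing with the canonical involution. If $n\ge3$, it must be a ring automorphism. Otherwise $f(c)=\lambda c^{-1}$ and $1+\lambda c^{-1}=\mu(1+c)^{-1}$ with $\lambda,\mu$ central, which would make every $c\in I$ quadratic.

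Now $f(c)=\lambda c$ and $1+\lambda c=\mu(1+c)$ force $f(c)=c$. So every automorphism of $\Gamma^*$ fixing $I'$ preserves $X^*$. By homogeneity, $X^*$ is a union of complete types over $I'$ in the group language. By compactness, $X$ is definable in the group.

Finally, for a fixed noncentral $c$, the map $\lambda\mapsto[c+\lambda]$ is a definable injection $\ell\to\Gamma$. It yields a definable injection $E\to\Gamma^{n^2}$. By what we have just proved, the image, its ring operations, and the resulting self-interpretation of $\Gamma$ are definable in the group. The corresponding self-interpretation of $E$ is definable in the ring. ∎

## 6. Bounded open subgroups

Let $k,G,\Gamma$ be as in Theorem C, and put $d=\dim G$. Let $\pi:\tilde G\to G$ be the covering, and let $\tilde\Gamma$ be the preimage of $\Gamma$ in $\tilde G(k)$.

On $k$-points, smooth morphisms are open and étale morphisms are local homeomorphisms. An étale chart shows that nonempty open subsets of $\tilde G(k)$ are Zariski dense. So $\Gamma$ is Zariski dense in $G$.

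Let $\tilde{\mathfrak g},\mathfrak g$ be the Lie algebras, and put $\mathfrak v=d\pi(\tilde{\mathfrak g})$. We use the following fact [Pi, Proposition 1.11].

- **(F5)** In the allowed characteristics, $\mathfrak v$ is a nontrivial absolutely irreducible $G$-module. Over an algebraic closure, it is the unique simple submodule of $\mathfrak g$ and the unique simple quotient of $\tilde{\mathfrak g}$.

The Lie algebra $\mathfrak v$ contains all root spaces, so it is nonabelian in these characteristics. The kernel of $G\to\mathrm{GL}(\mathfrak v)$ has no nontrivial geometric points. Its Lie algebra is a submodule of $\mathfrak g$ not containing $\mathfrak v$, hence is zero. We may therefore regard $G$ as a closed subgroup of $\mathrm{SL}(\mathfrak v)$.

Our aim is to express linear relations among the operators in $\Gamma$ in the language of groups. Write $[x,y]=xyx^{-1}y^{-1}$. The commutator map lifts to a $k$-morphism $\kappa:G\times G\to\tilde G$. Let $\mathcal F$ be the filter on $\Gamma$ generated by the images of the neighbourhoods of $1$ in $\tilde\Gamma$. Fix any $N\ge d^2$.

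**Lemma 6.1.** *The following sets, for $1\ne a\in\Gamma$, form a basis of $\mathcal F$:*
$$B_a=\Big\{\prod_{j=1}^N[g_jag_j^{-1},h_j]: g_j,h_j\in\Gamma\Big\}.$$

*Proof.* The sum of the spaces $(\operatorname{Ad}a'-1)\tilde{\mathfrak g}$, over all conjugates $a'$ of $a$ in $\Gamma$, is a submodule with nonzero image in $\mathfrak v$. By (F5) it is $\tilde{\mathfrak g}$. So for suitable conjugates $a_j$, the map $(w_j)\mapsto\prod_j\kappa(a_j,\pi w_j)$ from $\tilde G^N$ to $\tilde G$ is smooth at the identity. Hence $B_a\in\mathcal F$.

Conversely, $\prod_j\kappa(g_jag_j^{-1},h_j)$ tends to $1$ as $a\to1$, uniformly in $g_j,h_j\in\Gamma$. Indeed, each of its coordinates differs from the corresponding coordinate of $1$ by a finite sum $\sum_i f_i(a)f_i'(g,h)$, where $f_i(1)=0$ and the $f'_i$ are bounded. Since $\Gamma$ has nontrivial elements arbitrarily close to $1$, every member of $\mathcal F$ contains some $B_a$. ∎

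Let $F(x)$ be a word with constants in $\Gamma$ such that $F(1)=1$. Call $F$ *negligible* if there are $g_1,\dots,g_N\in\Gamma$ such that
$$\forall W\in\mathcal F\ \ \exists U\in\mathcal F\ \ \forall x\in U\ \ \exists w_1,\dots,w_N\in W:\quad F(x)=\prod_j[g_jxg_j^{-1},w_j].$$
By Lemma 6.1, this is a first-order condition on the constants of $F$.

For a formal sum $r=\sum_i\epsilon_i\gamma_i$, with $\epsilon_i=\pm1$ and $\gamma_i\in\Gamma$, and for $a,b\in\Gamma$, put
$$F_r(x)=\prod_i\gamma_ix^{\epsilon_i}\gamma_i^{-1},\qquad F_{a,r,b}(x)=\big[a,F_r([b,x])\big].$$
The differential of $F_{a,r,b}$ at $1$ is the operator $(a-1)r(b-1)$ on $\mathfrak g$.

**Lemma 6.2.** *The sum $r$ acts as zero on $\mathfrak v$ if and only if $F_{a,r,b}$ is negligible for all $a,b\in\Gamma$.*

*Proof.* Choose étale coordinates $\xi$ on $G$ and $y$ on $\tilde G$, defined near $1$ and vanishing there. Given $g_j\in\Gamma$, define $\Phi:G\times\tilde G^N\to\tilde G$ by
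$$\Phi(x,w)=\prod_j\kappa(g_jxg_j^{-1},\pi w_j).$$
Since $\Phi(1,w)=1$, we can write
$$y(\Phi(x,w))=Q(x,w)\,\xi(x),\qquad \xi(\pi\Phi(x,w))=Q'(x,w)\,\xi(x), \tag{6}$$
where $Q,Q'$ are $d\times d$ matrices of functions regular near $(1,1)$. At $x=1$, these matrices are the differentials with respect to $x$. Since $\Phi(x,1)=1$, both vanish at $(1,1)$.

Suppose that $F$ is negligible, with witnesses $g_j$. Fix $Y\in\tilde{\mathfrak g}\cong k^d$, and put $x(s)=\pi(y^{-1}(sY))$ for small $s\in k$. As $s\to0$,
$$s^{-1}\xi(x(s))\to d\pi(Y),\qquad s^{-1}\xi(F(x(s)))\to dF(d\pi Y).$$
By negligibility and (6), the second expression equals $Q'(x(s),w)$ times the first. Here $w$ can be taken in any prescribed neighbourhood of $1$ once $s$ is small enough. Since $Q'(1,1)=0$, we get $dF(d\pi Y)=0$.

So if all $F_{a,r,b}$ are negligible, then $(a-1)r(b-1)$ vanishes on $\mathfrak v$ for all $a,b$. Since $\mathfrak v$ is irreducible and nontrivial, $r$ vanishes on $\mathfrak v$.

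For the converse, we first choose the $g_j$. The derivative of $w\mapsto Q(1,w)$ at $1$ is
$$(Y_j)\longmapsto\Big(X\mapsto\sum_j\langle\operatorname{Ad}(g_j)X,Y_j\rangle\Big)\in\operatorname{Hom}(\mathfrak g,\tilde{\mathfrak g}). \tag{7}$$
Here $\langle\ ,\ \rangle:\mathfrak g\times\tilde{\mathfrak g}\to\tilde{\mathfrak g}$ is the equivariant pairing obtained by differentiating the commutator. It satisfies $d\pi\langle X,Y\rangle=[X,d\pi Y]$.

The maps $X\mapsto\langle\operatorname{Ad}(g)X,Y\rangle$, for $g\in\Gamma$ and $Y\in\tilde{\mathfrak g}$, span a $G\times G$-submodule of $\operatorname{Hom}(\mathfrak g,\tilde{\mathfrak g})$. Suppose it is proper. Over an algebraic closure, its annihilator in $\mathfrak g\otimes\tilde{\mathfrak g}^*$ then contains a simple submodule. Simple $G\times G$-modules are tensor products of simple $G$-modules, so by (F5) this submodule is $\mathfrak v\otimes\mathfrak v^*$. That says $[\mathfrak v,\mathfrak v]=0$, which is false.

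We can therefore choose $g_1,\dots,g_N$ so that (7) is surjective. Then the map $(x,w)\mapsto(x,Q(x,w))$ is smooth at $(1,1)$.

Suppose now that $r$ vanishes on $\mathfrak v$. Since $(b-1)\mathfrak g\subseteq\mathfrak v$, the lift
$$\tilde F(x)=\kappa\big(a,F_r([b,x])\big)$$
has zero differential at $1$. Thus $y(\tilde F(x))=J(x)\xi(x)$ for a matrix $J$ that is regular near $1$ and has $J(1)=0$.

By openness of smooth maps, for $x$ sufficiently close to $1$ we can solve $Q(x,w)=J(x)$ with $w$ in any prescribed neighbourhood of $1$. By (6) and local injectivity of $y$, we obtain $\tilde F(x)=\Phi(x,w)$. Applying $\pi$ shows that $F_{a,r,b}$ is negligible. ∎

*Proof of Theorem C.* Put $\mathcal A=\operatorname{End}_k(\mathfrak v)$. Let $R\subseteq\mathcal A$ be the ring generated by $\Gamma$, and let $R_m$ be the set of sums of at most $m$ elements of $\pm\Gamma$.

By Burnside's theorem, $\Gamma$ spans $\mathcal A$ over $k$. So the operators $g\operatorname{ad}(X)h$, with $g,h\in\Gamma$ and $X\in\mathfrak v$, span a nonzero two-sided ideal, which must be $\mathcal A$. For suitable $g_j,h_j\in\Gamma$, the map
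$$\tilde G^N\to\mathcal A,\qquad (w_j)\mapsto\sum_jg_j(\pi w_j-1)h_j$$
is therefore smooth at the identity. Hence $R_{2N}$ is a bounded neighbourhood of $0$. It follows that every element of $\mathcal A$ has the form $r/\lambda$, with $r,\lambda\in R_{2N}$ and $\lambda$ a nonzero scalar. The scalars in $R$ are exactly the elements that commute with $\Gamma$.

(1) By Lemma 6.2, the vanishing in $\mathcal A$ of a formal sum of any fixed length is definable in the pure group. So the pairs of formal sums $(r,\lambda)$ as above form a definable set. Equality, addition and multiplication of the fractions $r/\lambda$ are definable by clearing denominators.

This interprets $\mathcal A$ in $\Gamma$, together with its centre $k$ and the inclusion $\Gamma\to\mathcal A$. Naming matrix units makes the matrix entries of elements of $\Gamma$ definable functions. Conversely, evaluation of the fractions is definable in $(k,\Gamma)$. So both composite interpretations are definable.

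(2) Take $N$ large enough for both groups. By Lemmas 6.1 and 6.2, an isomorphism $\Gamma\to\Gamma'$ extends to a ring isomorphism $R\to R'$. Inverting the nonzero central elements extends it to $\mathcal A\to\mathcal A'$. This map is a homeomorphism, because the sets $\lambda R_{2N}$, $\lambda\in k^\times$, form a basis of neighbourhoods of $0$.

Let $\phi:k\to k'$ be its restriction to the centres. By Skolem–Noether, the ring isomorphism is conjugation by a $\phi$-semilinear bijection $\mathfrak v\to\mathfrak v'$. Taking the Zariski closures of $\Gamma$ and $\Gamma'$ gives the required isomorphism ${}^\phi G\to G'$. ∎

*Proof of Corollary D.* By Theorem C, we need only recall why $G(k)$ is bounded. Let $\gamma\in G(k)$. Some positive power of $\gamma$ has the same eigenvalues on $\mathfrak v$ as a $k$-point $t$ of a $k$-torus of $G$. In characteristic zero take the semisimple part, and in characteristic $p$ take a large $p$-power.

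This torus is anisotropic, so for each character $\chi$, the product of the values at $t$ of the Galois conjugates of $\chi$ is $1$. In the henselian case the valuation extends uniquely to the algebraic closure, so $\chi(t)$ is a unit. In the real closed case, $|\chi(t)|=1$.

Thus the traces of elements of $G(k)$ on $\mathfrak v$ are bounded. The group $G(k)$ contains a basis of $\mathcal A$, and the trace form is nondegenerate. So all matrix entries are bounded. ∎
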